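\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\h}{H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\begin{document}
\title{Galois sections and effective Mordell\\ for split hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a smooth, proper, geometrically connected curve of genus at least $2$ over a number field $F$, and consider the exact sequence
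$$(\ast_X)\quad 1\to \pi_1(X_{\overline F})\to \pi_1(X)\to G_F\to 1 .$$
Grothendieck conjectured that each of its sections comes from a rational point. A section is called a \emph{Selmer section} if, at every place $w$, it comes from a point $\xi_w\in X(F_w)$. The real section conjecture and the recently announced $p$-adic section conjecture \cite{OAI} imply that all sections are Selmer; we shall not use this. Two global questions remain, even for curves over $\Q$:

\medskip
is some local point $\xi_w$ of a Selmer section algebraic, at a finite place $w$, and can one compute the finite set $X(F)$?
\medskip

The first is a prediction of the section conjecture. The second is the effective Mordell problem, one of the main reasons for studying that conjecture.

Borne and Emsalem \cite{BE} explain how the cuspidalization of sections would reduce the section conjecture to orbicurves of genus $0$. A hyperelliptic curve is already an \'etale cover of such an orbicurve, with all multiplicities equal to $2$. However, the usual families of elliptic curves over the line degenerate at the orbifold points, so one cannot evaluate them on a section without cuspidalizing it first. In this article we construct families of abelian surfaces which do not degenerate, and we deduce the following statement.

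\begin{thm}\label{main}
Let $F$ be a totally real field of degree $d$, and $v$ a finite place whose residue field has odd cardinality $q$. Let $x:X\to\PP^1_F$ be a non-constant morphism, and $B\subset \PP^1(F)$ a finite set above which all ramification indices of $x$ are even. Assume that
$$\#B>(q+4)^{2^{d-1}} .$$
\begin{enumerate}
\item There is an algorithm which, given these data, terminates and returns $X(F)$.
\item For every Selmer section of $(\ast_X)$, the point $\xi_v\in X(F_v)$ is algebraic over $F$.
\end{enumerate}
In particular, both assertions hold, with $v=3$, for every hyperelliptic curve over $\Q$ having at least eight rational Weierstrass points.
\end{thm}

Thus the effective Mordell problem is solved for all curves $y^2=f(x)$ of genus at least $3$ with $f$ split over $\Q$. No hypothesis is made on the Mordell--Weil rank or on the Tate--Shafarevich group. For split curves of genus $2$ we need a mild explicit condition on the roots (Corollary \ref{genus2}). We do not prove the section conjecture or the cuspidalization conjecture for these curves: the point $\xi_v$ is shown to be algebraic, not rational. We also give no bound on the running time of the algorithm.

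Here is how this compares with earlier work. Betts and Stix \cite{BS} proved that the points $\xi_v$ form a finite set when $F$ has no CM subfield; their method does not show that these points are algebraic. Stoll \cite{St} treats curves mapping to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups. Alp\"oge and Lawrence \cite{AL} compute $X(F)$ in general, assuming the Hodge, Tate and Fontaine--Mazur conjectures. Modularity gives unconditional results for curves which map to a Hilbert modular variety, over $\Q$ \cite{vK,FvK} or over a totally real field of odd degree \cite{Al}. By a theorem of Bogomolov and Tschinkel \cite{BT}, every hyperelliptic curve has an \'etale cover of this kind over $\overline\Q$. As Alp\"oge points out \cite[\S1.1]{Al}, this would settle the hyperelliptic case if one could work over arbitrary number fields. The obstacle is that rational points of $X$ lift to that cover only over fields with complex places.

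The main new step is to remove this obstacle. The terms in the next statement are defined in \S\ref{frames} and \S\ref{sign}. A frame is a suitable choice of five points of $B$, and it determines an interval, its gap, at each real place.

\begin{thm}\label{constr}
To each frame one can attach a totally real extension $F_1/F$, a finite \'etale cover $Y\to X_{F_1}$ of degree $64$, and four families up to sign $A^{(1)},\dots,A^{(4)}$ on the proper curve $Y$, of abelian surfaces with multiplication by $\Z[\sqrt2]$, with the following properties.
\begin{enumerate}
\item[(a)] At each real place of $F_1$, the fibre of $Y$ above a real point $\xi$ of $X$ consists of real points if $x(\xi)$ lies in the gap.
\item[(b)] No $A^{(i)}$ is isotrivial on any geometric component of $Y$.
\item[(c)] If the frame is degenerate at a place $v\nmid2$, the construction can be made so that, for a place $v_1\mid v$ of $F_1$ and for every $y\in Y(\overline{F_{1,v_1}})$, at least one $A^{(i)}_y$ has potentially toric reduction.
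\end{enumerate}
\end{thm}

The cover is constructed in \S\ref{cover}. Its first step doubles a ramification index by means of an elliptic curve, an idea taken from \cite{BT}. The surfaces are constructed in \S\ref{surfaces}, from cyclic covers of degree $8$ of an elliptic curve branched at two points; for the corresponding local systems of rank two, see \cite{GP}. In \S\ref{conseq} we deduce Theorem \ref{main}. Property (a) allows us to apply potential modularity. Property (c) places the resulting Hilbert modular forms on Shimura curves, although our fields may have even degree, and it also gives the algebraicity. The use of modularity in finite descent goes back to \cite{HV} (see also \cite{PVZ,BG}), and the algorithm follows the pattern of \cite{AL}. The appendix provides the frames.

\section{Sections, orbicurves and frames}

\subsection{Selmer sections}\label{selmer}

We refer to \cite{Sx} for the following facts. Let $s$ be a Selmer section. At a finite place the point $\xi_w$ is unique. At a real place it may be moved freely in its connected component of $X(F_w)$.

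If $Y\to X$ is finite \'etale, $G_F$ acts through $s$ on the geometric fibre of $Y$. As a set with an action of the decomposition group $G_w$, this fibre is the fibre above $\xi_w$. If a point of the fibre is fixed by $G_K$, with $K/F$ finite, then $s|_{G_K}$ lifts to a section of a geometrically connected component of $Y_K$. This lift is Selmer, and its local points lie above those of $s$.

\subsection{Orbicurves}

From now on $F$ is totally real, and $x:X\to\PP^1_F$ has even ramification indices above a finite set $B\subset\PP^1(F)$. In the language of \cite{BE}, $x$ factors through the root stack $\sqrt[2]{B/\PP^1}$.

We call a non-zero function on a smooth proper curve \emph{even} if its order is even at every point. Adjoining a square root of an even function gives an \'etale double cover, which we allow to be disconnected. If $\infty\in B$, then $x-\alpha$ is even for every other $\alpha\in B$.

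\subsection{Frames}\label{frames}

\begin{defi}
Let $(\alpha_1,\alpha_2;\alpha_3,\alpha_4;\alpha_5)$ be distinct points of $B$, and choose the coordinate on $\PP^1_F$ so that $\alpha_5=\infty$.
\begin{enumerate}
\item These points form a \emph{frame} if, at every real place of $F$, the segment with ends $\alpha_1,\alpha_2$ is disjoint from the segment with ends $\alpha_3,\alpha_4$. The open interval between the two segments is the \emph{gap} at that place.
\item The frame is \emph{degenerate} at a finite place $v$ if $|c|_v<1$, where
$$c=\frac{(\alpha_2-\alpha_1)(\alpha_4-\alpha_3)}{(\alpha_3-\alpha_1)(\alpha_4-\alpha_2)} .$$
\end{enumerate}
\end{defi}

\section{A totally real \'etale cover}\label{cover}

\subsection{Definition}

Fix a frame, with $\alpha_5=\infty$, and put
$$a=\frac{\alpha_1+\alpha_2}2,\quad h=\frac{\alpha_2-\alpha_1}2,\quad a'=\frac{\alpha_3+\alpha_4}2,\quad h'=\frac{\alpha_4-\alpha_3}2,\quad \delta=a'-a .$$
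Let $k$ be a solution of
\begin{equation}\label{defk}
k+\frac1k=\frac{\delta^2-h^2-h'^2}{hh'}=\frac4c-2 .
\end{equation}
At each real place we have $|\delta|>|h|+|h'|$, so $|k+1/k|>2$. Hence $k\ne0,\pm1$, the field $F_1=F(k,\sqrt2)$ is totally real, and $k$ has everywhere the sign of $hh'$. If the frame is degenerate at $v\nmid 2$, then $|k+1/k|_v>1$. In that case we choose the root $k$ and a place $v_1\mid v$ of $F_1$ so that
\begin{equation}\label{ksmall}
|k|_{v_1}<1 .
\end{equation}

To the function field of $X_{F_1}$ we adjoin, in this order, solutions $r,r',n$ of
\begin{equation}\label{defn}
r+\frac1r=\frac{2(x-a)}h,\qquad r'+\frac1{r'}=\frac{2(a'-x)}{h'},\qquad n^2=k\,rr' .
\end{equation}

\begin{lem}\label{even}
These equations define an \'etale cover of $X_{F_1}$ of degree $8$. On each of its geometric components, $n$ is non-constant and the five functions $n$, $n\pm1$, $n\pm k$ are even.
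\end{lem}

\begin{proof}
Up to constants, the first two equations have discriminants $(x-\alpha_1)(x-\alpha_2)$ and $(x-\alpha_3)(x-\alpha_4)$, which are even. The functions $r,r'$ are units away from the poles of $x$. At a pole of $x$, of order $2j$, each has order $\pm2j$, so $rr'$ has order $0$ or $\pm4j$. Hence the third cover is \'etale and $n$ is even.

From \eqref{defn} we get
\begin{equation}\label{rel}
h(r+1/r)+h'(r'+1/r')=2\delta .
\end{equation}
If $rr'$ were constant, the left side would be a Laurent polynomial without constant term in the non-constant function $r$. Since $\delta\ne0$, this is impossible.

Put $\epsilon=h(r-1/r)-h'(r'-1/r')$. Squaring \eqref{rel} gives
$$\epsilon^2=4\Bigl(\delta^2-h^2-h'^2-hh'\bigl(rr'+\tfrac1{rr'}\bigr)\Bigr)=4hh'\Bigl(k+\frac1k-rr'-\frac1{rr'}\Bigr),$$
that is,
\begin{equation}\label{cos}
(1-n^2)(n^2-k^2)=\frac{k}{4hh'}\,n^2\epsilon^2 .
\end{equation}
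The four functions $n\pm1$, $n\pm k$ have pairwise disjoint sets of zeros, and their product is even. So their zeros have even order. Their poles are those of $n$.
\end{proof}

By the lemma, the functions
$$Z_1=\frac{(n^2-k^2)(1+n)}{1-n},\quad Z_2=\frac{2n(n+k)(1-k)}{1-n},\quad Z_3=\frac{2n(n-k)(1+k)}{1-n}$$
are even. We define $Y$ by adjoining their three square roots. It is an \'etale cover of $X_{F_1}$ of degree $64$. The function
$$\kappa=\frac{(1-n)^2\sqrt{Z_1}\sqrt{Z_2}\sqrt{Z_3}}{2n(n^2-k^2)}\qquad\text{satisfies}\qquad \kappa^2=(1-n^2)(1-k^2).$$

\subsection{Real points: proof of Theorem \ref{constr}(a)}

Fix a real place of $F_1$ and let $x$ lie in the gap. Then $|x-a|>|h|$, $|a'-x|>|h'|$, and $x-a$ and $a'-x$ have the same sign. So all choices of $r,r'$ are real, and $rr'$ has the sign of $hh'$, which is that of $k$. Hence $n$ is real.

By \eqref{cos}, $n^2$ lies between $1$ and $k^2$. As $Y$ is \'etale over $X_{F_1}$, the number of real points in a fibre is locally constant. We may therefore assume that $n^2\neq1,k^2$. Then
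$$Z_1=\frac{(n^2-k^2)(1-n^2)}{(1-n)^2}>0 .$$
Changing the sign of $k$ exchanges $Z_2$ and $Z_3$, so for these two we may assume $k>0$. If $k<|n|<1$, the numbers $n(n\pm k)$ and $(1\mp k)/(1-n)$ are positive. If $1<|n|<k$, the numbers $n/(1-n)$ and $(n\pm k)(1\mp k)$ are negative. In both cases $Z_2>0$ and $Z_3>0$. \qed

\section{Abelian surfaces with real multiplication}\label{surfaces}

\subsection{Families up to sign}\label{sign}

Put $\OO=\Z[\sqrt2]$. An \emph{$\OO$-surface} is an abelian surface with an action of $\OO$. In characteristic $0$, its full Tate module is free of rank $2$ over $\widehat\OO$, with cyclotomic determinant. In the case of good reduction, the $\OO$-linear trace of Frobenius lies in $\OO$ and is independent of $\ell$ (see \cite{Ri}). Over a $p$-adic field, an $\OO$-surface has either potentially good or potentially toric reduction, because $\OO$ acts on the character group of the toric part. Below, \emph{twist} always means quadratic twist.

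\begin{defi}
Let $Y$ be a smooth proper curve over a number field. A \emph{family up to sign} on $Y$ is a family $A$ of $\OO$-surfaces over a dense open subset, whose geometric local monodromy at each missing point is $\pm1$.
\end{defi}

Twisting by a uniformizer removes a local monodromy equal to $-1$. By the criterion of N\'eron--Ogg--Shafarevich, $Y$ is thus covered by finitely many open sets, over each of which a twist of $A$ extends to an abelian scheme. This has three consequences.
\begin{enumerate}
\item[(F1)] Every point $y\in Y(L)$, for any field extension $L$, has a fibre $A_y$. It is an $\OO$-surface over $L$, well defined up to twist.
\item[(F2)] Spreading out the open cover to a proper model gives a finite set $S$ of places with the following property. If $K$ is a finite extension, $w$ is not above $S$ and $y\in Y(K_w)$, then some twist of $A_y$ has good reduction.
\item[(F3)] For each connected component $Y'$, the Tate module defines a continuous homomorphism $\overline\rho_A:\pi_1(Y')\to\GL_2(\widehat\OO)/\{\pm1\}$, with cyclotomic determinant.
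\end{enumerate}

\subsection{Construction}

Let $L$ be the function field of a connected component of the curve $Y$ of \S\ref{cover}. Over $L$ we consider the curve of genus $1$
$$E:\quad \eta^2=(z^2-n^2)(z^2-k^2)$$
and its points
$$P=(1,\kappa),\qquad Q=(-1,\kappa),\qquad N=(n,0),\qquad R=(0,nk).$$
The involution $\iota(z,\eta)=(-z,\eta)$ exchanges $P$ and $Q$ and fixes $R$. The quotient $E/\iota$ has genus $0$, so $W+\iota W\sim P+Q$ for every point $W$.

\begin{lem}
The four points $M$ such that $2M\sim N+P$ are rational over $L$.
\end{lem}

\begin{proof}
Let $(e_1,e_2,e_3)=(-n,k,-k)$, $d_j=n-e_j$ and $\Delta=d_1d_2d_3$. In the coordinate $Z=\Delta/(z-n)$, the curve $E$ with origin $N$ has a Weierstrass equation with right side $\prod_j(Z+\Delta/d_j)$. At $P$, the factor $Z+\Delta/d_j$ takes the value
$$\frac{\Delta}{d_j}\cdot\frac{1-e_j}{1-n}=Z_j,$$
which is a square in $L$. By $2$-descent $P\in2E(L)$. The $2$-torsion is rational too.
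\end{proof}

Each choice of $M$ will give one of the four families. Put
$$\psi=(1-k^2)(z^2-n^2)+(1-n^2)(z^2-k^2)+2\kappa\eta,\qquad g=\frac{(z-n)^2\,\psi}{(z^2-1)^2} .$$
The norm of $\psi$ to $L(z)$ is $(n^2-k^2)^2(z^2-1)^2$, and $\psi(P)=\psi(Q)=4\kappa^2\ne0$. So $\psi$ has double zeros at $(\pm1,-\kappa)$ and double poles at the two points at infinity. It follows that $\dv g=4N-2P-2Q$. Choose $\varphi$ with $\dv\varphi=2M-N-P$, and let $f$ be a constant multiple of $g\varphi^4$. Then
$$\dv f=8M-6P-2Q .$$

The point $M$ differs from $N$, $\iota N$ and $R$, because $2N\sim2\iota N\not\sim N+P$ and $2R\sim P+Q\not\sim N+P$. We normalize $f$ by $f(R)=1$. Let $t$ be the function with divisor $M+\iota M-P-Q$ and $t(R)=1$. It comes from $E/\iota$, and $f\cdot\iota^*f=t^8$.

Let $D\to E$ be the cover $u^8=f$. We have $4M-3P-Q\sim2N-P-Q$, and this divisor is not principal since $z(P)\ne z(Q)$. So $\sqrt f$ defines a geometrically non-trivial \'etale double cover of $E$, and $D$ is geometrically connected. It has the automorphisms
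$$\zeta:u\mapsto\zeta_8u,\qquad \tilde\iota:(z,\eta,u)\mapsto(-z,\eta,t/u),$$
with $\tilde\iota^{\,2}=1$ and $\tilde\iota\zeta\tilde\iota=\zeta^{-1}$. We define abelian varieties over $L$ by
$$\Pi=(1-\zeta^4)\Jac(D),\qquad A=(1+\tilde\iota)\,\Pi .$$

Write $E^\circ=E\setminus\{P,Q\}$. Each of the four faithful characters $\chi$ of $\mu_8$ defines a local system on $E^\circ$ with non-trivial monodromy at $P$ and $Q$. Hence
$$\h^1(\Pi,\mathbb C)=\bigoplus_\chi\h^1(E^\circ,\chi),\qquad\dim\h^1(E^\circ,\chi)=2 .$$
Since $\tilde\iota$ exchanges $\chi$ and $\chi^{-1}$, the variety $A$ is a surface, and $\Pi$ is geometrically isogenous to $A^2$. The endomorphism $\zeta+\zeta^{-1}$ commutes with $\tilde\iota$ and has square $2$ on $\Pi$. It is defined over $L$ because $\sqrt2\in L$. Thus $A$ is an $\OO$-surface.

\subsection{Local monodromy}

\begin{prop}
The surface $A$ defines a family up to sign on $Y$.
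\end{prop}

\begin{proof}
Let $b$ be a complex point of $Y$. If $n(b)\notin\{0,\infty,\pm k\}$, then $E$ has good reduction at $b$, and $P,Q$ remain distinct. In the other cases $E$ degenerates as follows.
\begin{itemize}
\item If $n(b)=0$, the limit is $\eta^2=z^2(z^2-k^2)$, with a node at $z=0$. There $\psi=-k^2$, so $g$ has order $2$ on each branch.
\item If $n(b)=\infty$, put $\eta=n\eta'$ and $\kappa=n\kappa'$. The limit is $\eta'^2=k^2-z^2$, with a node at $z=\infty$. The function $g/n^4$ tends to
$$(2k^2-1-z^2+2\kappa'\eta')/(z^2-1)^2,$$
which has order $2$ on each branch.
\item If $n(b)=\pm k$, the limit has two components $\eta=\pm(z^2-k^2)$, meeting at $z=\pm k$. Both $P$ and $Q$ lie on the component $\kappa\eta=(1-k^2)(z^2-k^2)$. On it $\psi=4(1-k^2)(z^2-k^2)$, so $g$ has orders $3$ and $1$ at the two nodes.
\end{itemize}
In all three cases $P$ and $Q$ tend to distinct smooth points of one component. The monodromy of $E^\circ$ around $b$ is therefore the identity outside an annulus $U$, whose complement is connected. In the third case, $U$ consists of the two necks and the other component.

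The winding number of $g$ along a boundary circle of $U$ is not divisible by $4$, so the same holds for $f$. Hence every faithful $\chi$ is non-trivial on $U$, and has no cohomology on $U$ or on its boundary. By Mayer--Vietoris,
$$\h^1(E^\circ,\chi)\simeq\h^1(E^\circ\setminus U,\chi).$$
In the case of good reduction we take $U=\emptyset$.

Above the connected set $E^\circ\setminus U$, the monodromy of $D$ is an automorphism of a $\mu_8$-torsor, hence a power $\zeta^j$. So the monodromy acts on $\h^1(\Pi,\mathbb C)$ as $\zeta^j$. It commutes with $\tilde\iota$, which is defined over $L$. Therefore $\zeta^{2j}=1$, and the action is $\pm1$.
\end{proof}

\subsection{Variation: proof of Theorem \ref{constr}(b)}

The cover $D\to E$ has ramification index $4$ above $P$ and $Q$, where $u$ has orders $-3$ and $-1$. So $\omega=u\,dz/\eta$ is holomorphic on $D$, and so is $\omega'=-\tilde\iota^*\omega=(t/u)\,dz/\eta$. Both are forms on $\Pi$, and $\omega\omega'=t\,(dz/\eta)^2$.

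Consider the map $\Lambda=z^2:D\to\PP^1$. Its branch values are $0,\infty,1,k^2,n^2$, and only the last one moves. Above $n^2$ there are sixteen simple ramification points, lying over $N$ and $\iota N$. The Kodaira--Spencer class with respect to $n^2$ is represented by the vector field $\partial/\partial\Lambda$ near these points. Up to a non-zero constant, its pairing with $\omega\omega'$ is therefore given by Rauch's formula
$$\sum_{\Lambda(p)=n^2}\Res_p\frac{\omega\omega'}{d\Lambda}=16\,\Res_N\frac{t\,(dz/\eta)^2}{d\Lambda},$$
where we used invariance under $\iota$. The form $d\Lambda$ has a simple zero at $N$. The function $t$ is a unit there, since $N\notin\{M,\iota M,P,Q\}$. So the residue is non-zero. As $n$ is non-constant, the Hodge structure of $\Pi$ varies, and so does that of $A$. \qed

\subsection{Toric reduction: proof of Theorem \ref{constr}(c)}

We work over $\overline{F_{1,v_1}}$. The residue characteristic is odd, and $|k|<1$ by \eqref{ksmall}. Potentially good reduction means that the moduli point is integral, which is an open condition on $y$. So we may discard finitely many points $y$, and assume that the whole construction specializes at $y$.

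The cover $D\to E$ extends to an admissible $\mu_8$-cover of the stable model of $(E,P,Q)$ \cite{ACV}. Call a node or a component of the special fibre of this model \emph{split} if it has eight preimages. Let $\Gamma$ be the dual graph of the special fibre of the cover. The chain complex of $\Gamma$ shows that a faithful character of $\mu_8$ occurs in $\h_1(\Gamma,\mathbb C)$ with multiplicity
$$m=\#\{\text{split nodes}\}-\#\{\text{split components}\}.$$
If $m>0$, then $\Pi$, and hence $A$, has positive toric rank. A component containing $P$ or $Q$ is never split. We distinguish two cases.

\emph{First case: $P$ and $Q$ lie on a rational tail.} The node joining the tail to the other component $C$ is split, because $6+2\equiv0\pmod 8$. If $C$ is smooth, it is not split; otherwise the \'etale cover defined by $\sqrt f$ would be trivial. If $C$ is nodal and split, its own node is split. In all cases $m\geq1$.

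\emph{Second case: there is no such tail.} Then every component contains $P$ or $Q$, and it suffices to find a split node for one choice of $M$.

We first note that $|n|\ge1$. Otherwise the disc $|z|>\max(|n|,|k|)$ would lift to two discs in $E$, given by
$$\eta=\pm z^2\sqrt{(1-n^2/z^2)(1-k^2/z^2)} .$$
The points $P$ and $Q$ would lie in the same one, and we would be in the first case.

The annulus $|k|<|z|<1$ thus separates the branch points $\pm k$ from $\pm n$. It lifts to two annuli in $E$, neither of which disconnects $E$. So $E$ is a Tate curve, and these annuli run along its skeleton. Let $V$ be a concentric subannulus of one of them, contained in the tube of a node, on which $f$ and $\varphi$ are units for all four $M$. This node is split if the degree of $f$ on $V$, that is, the slope of $\log|f|$, is divisible by $8$.

On $V$ we have $|z-n|=|n|$, $|z^2-1|=1$, $|\eta|=|nz|$ and $|\kappa|\le|n|$. The first term of $\psi$ has absolute value $|n|^2$, and the other two are smaller. So $|g|=|n|^4$ is constant, and $\deg_Vf=4\deg_V\varphi$.

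Adding a $2$-torsion point to $M$ multiplies $\varphi$ by a function whose square root defines the corresponding \'etale double cover of $E$. Some \'etale double cover of a Tate curve is non-trivial over $V$, and for it this function has odd degree on $V$. So $\deg_V\varphi$ is even for a suitable $M$. \qed

\medskip
This completes the proof of Theorem \ref{constr}.

\section{Consequences of potential modularity}\label{conseq}

\subsection{From local surfaces to a global one}

We use the following published results.
\begin{enumerate}
\item[(M1)] An irreducible, totally odd, essentially self-dual, regular, weakly compatible system of $\ell$-adic representations over a totally real field becomes automorphic over a finite totally real extension \cite[Theorem 5.4.1]{BLGGT}.
\item[(M2)] The $\ell$-adic representations of a Hilbert newform of parallel weight $2$ are compatible with the local Langlands correspondence away from $\ell$. If the form is square-integrable at some finite place, they occur in the Tate module of the Jacobian of a Shimura curve \cite{Ca,Ta}.
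\end{enumerate}
The next statement is a known type of consequence; compare \cite{Sn,BG}. We include the proof.

\begin{prop}\label{global}
Let $K$ be totally real, and let $\rho:G_K\to\GL_2(\widehat\OO)$ be continuous with cyclotomic determinant. Assume that, for every finite place $w$, $\rho|_{G_w}$ is the Tate module of an $\OO$-surface $A_w$ over $K_w$. Assume also that $A_w$ has good reduction for almost all $w$, and potentially toric reduction for some $w=w_0$. Then there is an $\OO$-surface $A$ over $K$ such that, for all $\ell$, $V_\ell A$ is $\OO$-linearly isomorphic to the rational $\ell$-adic component of $\rho$.
\end{prop}

\begin{proof}
The $\lambda$-adic components $\rho_\lambda$ have Frobenius traces $a_w\in\OO$ independent of $\lambda$. They are de Rham with Hodge--Tate weights $\{0,1\}$, crystalline at the good places, and totally odd. They are absolutely irreducible. Indeed, a de Rham character of $G_K$ is a power of the cyclotomic character up to finite order, whereas the Frobenius eigenvalues of $\rho_\lambda$ have absolute value $\sqrt{\Nm w}$.

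By (M1), the system comes from a Hilbert newform of parallel weight $2$ over a totally real extension $K'$. Fix $\lambda\mid\ell$ with $w_0\nmid\ell$. Inertia at $w_0$ has infinite image under $\rho_\lambda$, so the form is a twist of Steinberg above $w_0$. By (M2) and Weil restriction from $K'$ to $K$, $\rho_\lambda$ occurs in $V_\ell J\otimes\overline\Q_\ell$ for some simple abelian variety $J$ over $K$.

Let $H$ be the centre of the division algebra $\End^0_K(J)$, and $e$ its index. By Faltings' theorem \cite{Fa},
$$V_\ell J\otimes\overline\Q_\ell=\bigoplus_{\tau:H\to\overline\Q_\ell}W_\tau^{\,e},$$
with the $W_\tau$ irreducible, pairwise non-isomorphic and of equal dimension. This dimension is $2$, so $\dim J=e[H:\Q]$. The division algebra acts on the rational character group of the potential toric part of $J$ at $w_0$, which is non-zero. Hence $e^2[H:\Q]\le\dim J$, and $e=1$.

The $H$-linear Frobenius traces of $J$ generate $H$, since the $W_\tau$ are distinct. Under one $\tau$ they become the $a_w$. So $H\subset\Q(\sqrt2)$, and we take for $A$ an $\OO$-surface in the isogeny class $J\otimes_H\Q(\sqrt2)$. Its traces are the $a_w$, and Chebotarev's theorem concludes.
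\end{proof}

The following lemma is Serre's argument for Tate curves \cite[Chapter IV, A.1]{Se}, with coefficients in $\OO$.

\begin{lem}\label{tate}
Let $A,A'$ be $\OO$-surfaces with potentially toric reduction over a finite extension $L$ of $\Q_p$. If $V_pA\simeq V_pA'$, compatibly with $\OO$ and $G_L$, then $A$ and $A'$ are isogenous over $\overline L$.
\end{lem}

\begin{proof}
After enlarging $L$ we can write $A=(\mathbb G_m\otimes\OO)/\OO\mathbf q$, with $\mathbf q\in L^\times\otimes\OO$ and $\ord\mathbf q\in\OO\setminus\{0\}$. We do the same for $A'$, and use additive notation. The module $V_pA$ is an extension of $\OO\otimes\Q_p$ by $\OO\otimes\Q_p(1)$, whose class is the Kummer class $[\mathbf q]$. An isomorphism respects this filtration, so $[\mathbf q']=\gamma[\mathbf q]$ with $\gamma\in\OO\otimes\Q_p$. Taking valuations gives $\gamma=\ord\mathbf q'/\ord\mathbf q$. The element $(\ord\mathbf q)\,\mathbf q'-(\ord\mathbf q')\,\mathbf q$ thus has trivial rational Kummer class, so it is torsion. This gives the isogeny.
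\end{proof}

\subsection{Sections}

\begin{thm}\label{sections}
Fix a frame which is degenerate at a place $v\nmid2$. Let $s$ be a Selmer section such that $x(\xi_w)$ lies in the gap for every real place $w$. Then $\xi_v$ is algebraic over $F$.
\end{thm}

\begin{proof}
Let $G_K$ be the kernel of the action of $G_{F_1}$, through $s$, on the fibre of $Y$. By \S\ref{selmer} and Theorem \ref{constr}(a), all complex conjugations act trivially, so $K$ is totally real. The section $s|_{G_K}$ lifts to a Selmer section $s'$ of a component of $Y_K$, with local points $y_w$. Choose a place $w_0\mid v_1$ of $K$. By Theorem \ref{constr}(c), some $A^{(i)}_{y_{w_0}}$ has potentially toric reduction.

Consider the homomorphism $\overline\rho_{A^{(i)}}\circ s'$ given by (F3). At every place $w$, finite or real, the Tate module of $A^{(i)}_{y_w}$ lifts it to $\GL_2(\widehat\OO)$. The obstruction to a global lift lies in $\h^2(G_K,\pm1)=\Br(K)[2]$, so it vanishes by the Hasse principle. Let $\rho$ be a lift.

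Each $\rho|_{G_w}$ is the Tate module of a twist $A_w$ of $A^{(i)}_{y_w}$. For almost all $w$, some twist of $A_w$ has good reduction by (F2), and $A_w[3]$ is unramified. Then $A_w$ itself has good reduction. Proposition \ref{global} gives an $\OO$-surface $A$ over $K$, which is potentially toric at $w_0$.

By Lemma \ref{tate}, $A^{(i)}_{y_{w_0}}$ is geometrically isogenous to $A$, so it descends to $\overline\Q$. If $y_{w_0}$ were transcendental, this surface would be a generic fibre of $A^{(i)}$, contrary to Theorem \ref{constr}(b). So $y_{w_0}$ is algebraic, and so is its image $\xi_v$.
\end{proof}

\subsection{Rational points}

\begin{thm}\label{points}
Fix a frame which is degenerate at a place $v\nmid2$. One can compute the set of $\xi\in X(F)$ such that $x(\xi)$ lies in the gap at every real place.
\end{thm}

\begin{proof}
The cover $Y$ and the curves $D$ are given by equations. Jacobians, their subvarieties, torsion subschemes and integral models can then be computed, if necessary by exhaustive search; see \cite{AL} for such routines.

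\emph{Step 1: the field.} Compute a finite set $S$ of places of $F_1$, containing those above $2$, for which (F2) holds for the four families, and outside which $Y\to X_{F_1}$ extends to a finite \'etale morphism of proper models. Let $K$ be the compositum of the totally real extensions of $F_1$ of degree at most $64$ unramified outside $S$. It is computable by Hermite--Minkowski. By Theorem \ref{constr}(a), every point $\xi$ of the statement lifts to $Y(K)$. So it suffices to compute $Y(K)$.

View $S$ as a set of places of $K$, and enlarge it so that the ring of $S$-integers is principal. For $y\in Y(K)$, twist $A^{(i)}_y$ by a generator of the product of its bad primes outside $S$. By (F2), the result has good reduction outside $S$.

\emph{Step 2: traces.} By Faltings' lemma and the isogeny theorem (\cite{Fa}; see also \cite{Al}), we can compute a finite set $\Sigma$ of places outside $S$ with the following property. Two abelian surfaces over $K$, with good reduction outside $S$ and the same Frobenius traces at $\Sigma$, are isogenous. Call a \emph{candidate} a family of integers $\tau=(\tau_{i,w})$, for $1\le i\le4$ and $w\in\Sigma$, with $|\tau_{i,w}|\le4\sqrt{\Nm w}$. There are finitely many candidates, and each $y\in Y(K)$ gives one, through the twists of Step 1.

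Say that $\tau$ \emph{survives at level $j$} if there are homomorphisms $\rho_1,\dots,\rho_4:G_K\to\GL_2(\OO/j!)$ such that:
\begin{enumerate}
\item[(i)] $\det\rho_i$ is cyclotomic, and each $\ell$-primary part of $\rho_i$ is unramified outside $S$ and $\ell$;
\item[(ii)] for $w\in\Sigma$, the trace of Frobenius on the $2$-primary part of $\rho_i$, viewed as a free module of rank $4$ over $\Z_2/j!$, is the class of $\tau_{i,w}$;
\item[(iii)] for each finite place $w$ with $\Nm w\le j$, there is $y\in Y(K_w)$ such that every $\rho_i|_{G_w}$ is the $j!$-torsion of a twist of $A^{(i)}_y$.
\end{enumerate}
This is decidable. The homomorphisms satisfying (i) form a finite computable set. There are finitely many twists over $K_w$, so (iii) asks for a $K_w$-point on one of finitely many explicit curves, which are finite \'etale over the open sets of \S\ref{sign}.

\emph{Step 3: two searches.} For each candidate $\tau$, we search in parallel for:
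\begin{enumerate}
\item[(A)] an abelian surface over $K$, with good reduction outside $S$, whose traces at $\Sigma$ are $(\tau_{i,w})_{w}$ for at least one $i$;
\item[(B)] a level at which $\tau$ does not survive.
\end{enumerate}
We claim that one of the searches stops. Suppose that (B) does not. By K\"onig's lemma there are $\rho_i:G_K\to\GL_2(\widehat\OO)$ whose reductions satisfy (i)--(iii) at all levels. For fixed $w$, the points $y$ allowed in (iii) form a decreasing sequence of non-empty closed subsets of the compact space $Y(K_w)$. Let $y_w$ lie in all of them. As there are finitely many twists, each $\rho_i|_{G_w}$ is the Tate module of a twist of $A^{(i)}_{y_w}$.

As in the proof of Theorem \ref{sections}, these twists have good reduction for almost all $w$. By Theorem \ref{constr}(c), Proposition \ref{global} applies to some $\rho_i$. The resulting surface has good reduction outside $S$ by (i), and the required traces by (ii). So (A) stops.

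A candidate coming from a point of $Y(K)$ survives at all levels. We have therefore computed a finite list of abelian surfaces such that, for every $y\in Y(K)$, a twist of some $A^{(i)}_y$ is isogenous over $K$ to a member of the list.

\emph{Step 4: heights.} The isogeny estimate of Masser and W\"ustholz, in the explicit form \cite[Th\'eor\`eme 1.4]{GR}, bounds the degree of some such isogeny in terms of $[K:\Q]$ and the height of the member of the list. This gives a computable bound on the stable Faltings height of $A^{(i)}_y$.

Over a finite cover of a dense open subset of $Y$, the family $A^{(i)}$ is isogenous to a principally polarized family with a theta structure. Its theta constants define a computable map to projective space, which is non-constant on each component by Theorem \ref{constr}(b). The height of the theta constants is bounded explicitly in terms of the Faltings height, and conversely \cite{Pa}. So the image of a point above $y$ has bounded height and degree, and Northcott's theorem confines $y$ to a computable finite set. We test these points, and the finitely many points outside the open subset.
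\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

The rational points above $B$ are found directly. If $\xi\in X(F)$ and $x(\xi)\notin B$, Proposition \ref{exist} of the appendix gives a frame, degenerate at $v$, whose gaps all contain $x(\xi)$. Applying Theorem \ref{points} to each of the finitely many such frames proves the first assertion.

For the second, move the real local points of the section so that $x(\xi_w)\notin B$. Then apply Proposition \ref{exist} and Theorem \ref{sections}. \qed

\subsection{Curves of genus two}

\begin{cor}\label{genus2}
Let $X/\Q$ be a curve of genus $2$ with rational branch points $a_i$, $i\in\Z/6$, numbered in cyclic order on $\PP^1(\mathbb R)$. For $i=1,2,3$, let $c_i$ be the cross-ratio $c$ of $(a_i,a_{i+1};a_{i+3},a_{i+4})$. Assume that two of the $c_i$ have numerators divisible by odd primes $p$ and $p'$, respectively. Then $X(\Q)$ is computable, and for every Selmer section, $\xi_p$ or $\xi_{p'}$ is algebraic.
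\end{cor}

\begin{proof}
The quadruple $(a_i,a_{i+1};a_{i+3},a_{i+4})$ is completed to a frame by $a_{i+2}$, and also by $a_{i+5}$. The two gaps cover the circle, except for the arcs $[a_i,a_{i+1}]$ and $[a_{i+3},a_{i+4}]$. So two values of $i$ cover the complement of the branch points. Apply Theorems \ref{sections} and \ref{points}.
\end{proof}

For example, the corollary applies with $p=p'=3$ to
$$y^2=e\,x(x-1)(x-4)(x-7)(x-9)$$
for every $e\in\Q^\times$, since $c_2=3/8$ and $c_3=3/7$.

The hypothesis holds for a set of density $1$ of sextuples of integers. Indeed, it holds if each pair of roots is, for some odd prime $p$, the only pair congruent modulo $p$. For a given pair this event has probability asymptotic to $1/p$, independently for different $p$, and $\sum1/p$ diverges.

\begin{rem}
Parts (a) and (b) of Theorem \ref{constr} hold for every frame. In Theorem \ref{points}, degeneracy is used only through Proposition \ref{global}. To remove it by this method, and so treat all hyperelliptic curves over $\Q$ with five rational Weierstrass points, one would need abelian varieties attached to Hilbert newforms over fields of even degree with no square-integrable finite component. Their existence is an open problem.
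\end{rem}

\appendix
\section{Existence of degenerate frames}

\begin{prop}\label{exist}
Keep the hypotheses of Theorem \ref{main}. For each real place $w$, let $x_w\in\PP^1(F_w)\setminus B$. Then there is a frame, degenerate at $v$, whose gap at each $w$ contains $x_w$.
\end{prop}

\begin{proof}
Cutting the circle $\PP^1(F_w)$ at $x_w$ gives a linear order on $B$. By the theorem of Erd\H{o}s and Szekeres, a sequence of more than $s^2$ distinct real numbers has a monotone subsequence of more than $s$ terms. Applying this $d-1$ times, we find $b_1,\dots,b_m\in B$, with $m=q+5\geq 8$, monotone for all $d$ orders. For $i<i'<e<j<j'$, the tuple $(b_i,b_{i'};b_j,b_{j'};b_e)$ is then a frame whose gaps contain the $x_w$.

View the $b_i$ as ends of the Bruhat--Tits tree of $F_v$, whose vertices have valency $q+1$. The frame above is degenerate at $v$ exactly when the geodesics $(b_i,b_{i'})$ and $(b_j,b_{j'})$ are disjoint. Suppose that this never happens.

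Let $I$ and $J$ be triples of indices with $\max I+1<\min J$. The corresponding tripods have the same centre. Otherwise we could choose, in each tripod, two legs which do not start towards the centre of the other, and they would form disjoint geodesics.

Let $o$ be the centre of the tripod of $b_1,b_2,b_3$. Every triple among $b_5,\dots,b_m$ has centre $o$. Comparing with $b_{m-2},b_{m-1},b_m$, we see that every triple among $b_1,\dots,b_{m-4}$ has centre $o$ as well. These $q+1$ ends therefore leave $o$ in distinct directions, and use all of them. So $b_{m-3}$ leaves $o$ in the same direction as some $b_i$ with $i\le m-4$. On the other hand $b_{m-3},b_{m-1},b_m$ leave $o$ in distinct directions, since $m-3\ge5$. Hence $(b_i,b_{m-3})$ and $(b_{m-1},b_m)$ are disjoint. Taking $e=m-2$ gives a contradiction.
\end{proof}

\end{document}
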